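# Sharp interface limits without minimality for anisotropic phase field models in structural optimization and curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp interface limit of arbitrary stationary points of the phase field problem in structural optimization. The objective functional, the contrast between the two materials, the eigenstrain and the dimension are general, and the interfacial energy may be anisotropic. Under an energy bound alone, the diffuse interfaces converge to an integral varifold which satisfies the sharp interface optimality condition. This follows from a compactness theorem for phase fields whose capillary stress is balanced by an equi-integrable stress. The same theorem shows that the anisotropic Allen–Cahn equation converges, for all times, to an integral Brakke flow by anisotropic mean curvature. The results of Hutchinson–Tonegawa, Ilmanen and Tonegawa thus extend to all smooth uniformly convex norms, without assuming stability or convergence of the energies. An entropy estimate takes the place of the monotonicity formula.

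## 1 Introduction

Phase field methods are widely used to distribute two elastic materials optimally in a container $\Omega\subset\mathbb R^d$. A design is a function $\varphi$ whose values $\pm1$ represent the materials. In simplified form the problem reads

$$
\min_\varphi\ j_\varepsilon(\varphi):=J(\mathbf u)+\gamma E_\varepsilon(\varphi),\qquad E_\varepsilon(\varphi):=\int_\Omega\frac\varepsilon2F(\nabla\varphi)^2+\frac1\varepsilon\psi(\varphi)\,dx, \tag{1}
$$

where $\mathbf u$ is the displacement of the design $\varphi$ and $F$ is a norm. The Euclidean norm gives the usual perimeter penalization. Anisotropic energies are used, for example, in additive manufacturing [20].

For Euclidean $F$, Blank, Garcke, Hecht and Rupprecht [7] proved $\Gamma$-convergence of (1) and convergence of the optimality system along global minimizers. However, (1) is not convex, and descent methods only find stationary points. For these the energies need not converge to the perimeter of the limit design, so the argument of [7] does not apply. The limit has been derived by formal asymptotics in [6].

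The established way to avoid minimality is to follow the energy measures instead of the phases. In the isotropic case, Hutchinson and Tonegawa [21] showed that critical points of $E_\varepsilon$ converge to integral varifolds. Extensions cover chemical potentials bounded in $W^{1,p}$ with $p>d/2$ [33] (see also [30]), and diffuse mean curvature bounded in $L^2$ for $d\le3$ [29] or in $L^q$ with $q>d-1$ [28]. For the Allen–Cahn equation, convergence to a Brakke flow is due to Ilmanen [22] and integrality to Tonegawa [32].

These proofs rest on a monotonicity formula, and (1) obstructs them in two ways. First, the chemical potential is quadratic in the strains, and there is no bound on its derivatives. Varifold limits with elasticity were studied in [19] in the weaker framework of Chen [11], which does not give integrality. Second, the monotonicity formula is special to the area functional [1]. For anisotropic energies, De Rosa and Pigati [16] obtained integral limits of critical points that are stable or have bounded Morse index. The anisotropic Allen–Cahn equation is known to converge in the level set sense [17], and to a $BV$ solution if convergence of the energies is assumed [23].

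We remove both obstructions. Theorem 3 gives equipartition of energy and integrality whenever the chemical potential and the balancing stress are equi-integrable. Neither condition can be relaxed to a bound in $L^1$. We deduce the sharp interface limit of stationary points of (1), which to our knowledge is new even for Euclidean $F$ (Theorem 7). We also obtain the anisotropic versions of [21] (Corollary 5) and of [22, 32] (Theorem 9).

The main step is a lower density bound. Such bounds are closely related to the anisotropic Michael–Simon inequality, on which there has been decisive recent progress by De Philippis and Pigati [15], Firester and Tsiamis [18], and De Philippis, Gennaioli, Pigati and Rindler [14]. The last of these works is closest to ours. As there, we use that all averages of the stress tensor satisfy a rank condition, which comes from the atomic condition of [13]. We need an estimate for diffuse densities that tolerates errors which are small in $L^1$ without any rate, and we prove it directly. For integrality we use Allard's strong constancy lemma [2], as is also done in [16].

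Section 2 states the assumptions and results. The entropy estimate is derived in Section 3 and the compactness theorem in Section 4. Section 5 contains the proofs for the two models.

## 2 The models and the convergence results

### 2.1 Notation and assumptions

**(A1)** $\Omega\subset\mathbb R^d$ is a bounded Lipschitz domain, $d\ge2$, and $n:=d-1$.

**(A2)** $F$ is a norm on $\mathbb R^d$, smooth away from $0$, and $G:=\frac12F^2$ has positive definite Hessian away from $0$.

**(A3)** Either $K=[-1,1]$ and $\psi(s)=\frac12(1-s^2)$ (double obstacle potential), or $K=\mathbb R$ and $\psi(s)=\frac14(1-s^2)^2$. Phase fields belong to $H^1(\Omega)$, take values in $K$ and have finite energy.

By (A2), $DG$ is Lipschitz and strongly monotone. We set $\Phi(s):=\int_{-1}^s\sqrt{2\psi}$ and $c_0:=\Phi(1)$. We write $(DX)_{ij}=\partial_jX_i$, take divergences row by row and use the Frobenius norm for matrices. Equi-integrability includes boundedness in $L^1$. The parameter $\varepsilon$ runs through a sequence tending to zero, and subsequences are not relabelled. For rectifiable measures and reduced boundaries $\partial^*$ we refer to [3].

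The energy density, discrepancy and capillary stress of a phase field $\varphi_\varepsilon$ are

$$
e_\varepsilon:=\varepsilon G(\nabla\varphi_\varepsilon)+\frac{\psi(\varphi_\varepsilon)}\varepsilon,\qquad \xi_\varepsilon:=\varepsilon G(\nabla\varphi_\varepsilon)-\frac{\psi(\varphi_\varepsilon)}\varepsilon,
$$

$$
T_\varepsilon:=e_\varepsilon I-\varepsilon\nabla\varphi_\varepsilon\otimes DG(\nabla\varphi_\varepsilon)=e_\varepsilon I-(e_\varepsilon+\xi_\varepsilon)N(\nu_\varepsilon),\qquad N(p):=\frac{p\otimes DF(p)}{F(p)}. \tag{2}
$$

Here $\nu_\varepsilon:=\nabla\varphi_\varepsilon/|\nabla\varphi_\varepsilon|$, with any unit vector chosen where the gradient vanishes. The first variation of $E_\varepsilon$ along a vector field $X$ is $\int T_\varepsilon:DX$.

**Definition 1.** A function $v_\varepsilon\in L^1(\Omega)$ is a *chemical potential* of $\varphi_\varepsilon$ if

$$
\int_\Omega\varepsilon DG(\nabla\varphi_\varepsilon)\cdot\nabla\eta+\frac1\varepsilon\psi'(\varphi_\varepsilon)\eta\le\int_\Omega v_\varepsilon\eta \tag{3}
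$$

for all compactly supported $\eta\in H^1\cap L^\infty$ with $\varphi_\varepsilon-\eta\in K$ a.e.

If $\varphi_\varepsilon\in H^2_{loc}$, the equation associated with (3) holds a.e. off the contact set $\{\varphi_\varepsilon\in\partial K\}$, and $\nabla\varphi_\varepsilon=0$ a.e. on it. In this case

$$
\operatorname{div}T_\varepsilon=v_\varepsilon\nabla\varphi_\varepsilon. \tag{4}
$$

**Definition 2.** Let $M\subset\Omega$ be countably $n$-rectifiable with unit normal $\nu$, and let $\theta:M\to\mathbb N$ be integrable. We identify this integral varifold with the measure $\mu:=c_0\theta F(\nu)\,\mathcal H^n\llcorner M$. Its first variation is

$$
\delta\mu(X):=\int(I-N(\nu)):DX\,d\mu=c_0\int_M\theta\,\big(F(\nu)\operatorname{div}X-\nu\cdot DX\,DF(\nu)\big)\,d\mathcal H^n .
$$

We say that $(\varphi_\varepsilon)$ has the *integral limit* $(\varphi_0,\mu)$ if:

1. $\varphi_\varepsilon\to\varphi_0\in BV(\Omega,\{\pm1\})$ in $L^1(\Omega)$;
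2. $\xi_\varepsilon\to0$ in $L^1_{loc}(\Omega)$;
3. $\int\Psi(x,\nu_\varepsilon)e_\varepsilon\,dx\to\int\Psi(x,\nu)\,d\mu$ for all $\Psi\in C_c(\Omega\times S^n)$ that are even in the second variable;
4. $\{\theta\text{ is odd}\}=\Omega\cap\partial^*\{\varphi_0=1\}$ up to an $\mathcal H^n$-null set.

By (2), these properties imply $\int T_\varepsilon:DX\to\delta\mu(X)$ for all $X\in C^1_c(\Omega,\mathbb R^d)$.

### 2.2 Compactness of diffuse interfaces

**Theorem 3.** *Assume (A1)–(A3), $\sup_\varepsilon E_\varepsilon(\varphi_\varepsilon)<\infty$, and the following:*

**(H1)** *The $\varphi_\varepsilon$ have equi-integrable chemical potentials $v_\varepsilon$, and $\int_\Omega|v_\varepsilon|(|\varphi_\varepsilon|-1)^+\to0$.*

**(H2)** *$\operatorname{div}T_\varepsilon=\operatorname{div}\Sigma_\varepsilon+b_\varepsilon$ in distributions, with $(\Sigma_\varepsilon)$ equi-integrable and $(b_\varepsilon)$ bounded in $L^1$.*

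*Then a subsequence of $(\varphi_\varepsilon)$ has an integral limit.*

The second part of (H1) is automatic for the double obstacle potential. The proof is given in Section 4.

**Remark 4.** A bound in $L^1$ suffices in neither hypothesis. Take $F=|\cdot|$ and the double obstacle potential.

1. Spread about $r^{-n}$ balls of radius $r$ evenly over $\Omega$, with $\varepsilon\ll r\to0$, and use the optimal profile across each sphere. Then $\|v_\varepsilon\|_{L^1}=O(\varepsilon/r)$ and $\Sigma_\varepsilon:=T_\varepsilon$ is bounded in $L^1$. The energy converges to a multiple of Lebesgue measure.
2. Take $\sin\max\{a-|x_1|/\varepsilon,-\pi/2\}$ with $|a|<\pi/2$, and round the kink on a scale much smaller than $\varepsilon$. Then (H2) holds and $v_\varepsilon$ is bounded in $L^1$. The limit density $2\Phi(\sin a)$ can be any number in $(0,2c_0)$.

**Corollary 5.** *Assume (A1)–(A3). Let $\varphi_\varepsilon$ have bounded energy and constant chemical potentials $\lambda_\varepsilon\to\lambda_0$. Then a subsequence has an integral limit, and $\delta\mu(X)=\lambda_0\int\varphi_0\operatorname{div}X$ for all $X\in C_c^1(\Omega,\mathbb R^d)$.*

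*Proof.* By elliptic regularity $\varphi_\varepsilon\in H^2_{loc}$. Hence (4) gives (H2) with $\Sigma_\varepsilon=\lambda_\varepsilon\varphi_\varepsilon I$ and $b_\varepsilon=0$. The energy bound gives (H1). $\square$

### 2.3 Stationary points in structural optimization

We use the double obstacle potential and the setting of [7].

**(A4)** $\partial\Omega$ is the disjoint union of $\Gamma_D$ and $\Gamma_g$, with $\mathcal H^n(\Gamma_D)>0$. The loads satisfy $\mathbf f\in L^2(\Omega)$ and $\mathbf g\in L^2(\Gamma_g)$. The elasticity tensor $\mathcal C$ and the symmetric eigenstrain $\overline{\mathcal E}$ are $C^1$ on $[-1,1]$. The tensor $\mathcal C$ has the usual symmetries and is uniformly positive definite on symmetric matrices.

**(A5)** $J(\mathbf u)=\int_\Omega h_\Omega(x,\mathbf u)+\int_{\Gamma_g}h_\Gamma(x,\mathbf u)$. Each integrand $h$ is measurable in $x$ and $C^1$ in $\mathbf u$, with $h(\cdot,0)\in L^1$ and $|D_2h(x,\mathbf u)|\le a(x)+C|\mathbf u|$ for some $a\in L^2$.

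Let $\mathcal E$ be the symmetrized gradient, and let $\mathbf H^1_D$ consist of the $H^1$ fields vanishing on $\Gamma_D$. The state and adjoint state $\mathbf u,\mathbf q\in\mathbf H^1_D$ of a design $\varphi$ are determined by

$$
\int_\Omega\sigma:\mathcal E(\mathbf w)=\int_\Omega\mathbf f\cdot\mathbf w+\int_{\Gamma_g}\mathbf g\cdot\mathbf w,\qquad\int_\Omega\sigma^*:\mathcal E(\mathbf w)=J'(\mathbf u)\mathbf w\qquad\forall\mathbf w\in\mathbf H^1_D,
$$

where $\sigma:=\mathcal C(\varphi)(\mathcal E(\mathbf u)-\overline{\mathcal E}(\varphi))$ and $\sigma^*:=\mathcal C(\varphi)\mathcal E(\mathbf q)$. We define

$$
\begin{aligned}
W&:=\big(\mathcal C(\varphi)\overline{\mathcal E}'(\varphi)-\mathcal C'(\varphi)(\mathcal E(\mathbf u)-\overline{\mathcal E}(\varphi))\big):\mathcal E(\mathbf q),\\
\mathcal S&:=D\mathbf u^T\sigma^*+D\mathbf q^T\sigma-(\sigma:\mathcal E(\mathbf q))I,\\
\mathbf k&:=D\mathbf u^TD_2h_\Omega(x,\mathbf u)+D\mathbf q^T\mathbf f .
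\end{aligned}
$$

The function $W$ is the derivative of the objective with respect to $\varphi$. Its derivative under transport of $\varphi$ along a compactly supported field $X$ is $\int\mathcal S:DX-\mathbf k\cdot X$. This is the formula of [7], with the material derivative eliminated by the adjoint equation. We impose the volume constraint $\int_\Omega\varphi\le\beta|\Omega|$, where $|\beta|<1$.

**Definition 6.** An admissible design $\varphi_\varepsilon$ is *stationary with residual* $r_\varepsilon\in L^2(\Omega)$ if there is $\lambda_\varepsilon\ge0$ with $\lambda_\varepsilon(\int\varphi_\varepsilon-\beta|\Omega|)=0$ such that $-(W_\varepsilon+\lambda_\varepsilon+r_\varepsilon)/\gamma$ is a chemical potential of $\varphi_\varepsilon$ and

$$
\int_\Omega(\gamma T_\varepsilon+\mathcal S_\varepsilon+\lambda_\varepsilon\varphi_\varepsilon I):DX=\int_\Omega(\mathbf k_\varepsilon+r_\varepsilon\nabla\varphi_\varepsilon)\cdot X\qquad\forall X\in C_c^1(\Omega,\mathbb R^d). \tag{5}
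$$

For $r_\varepsilon=0$ these are the interior parts of the two first order conditions in [7], obtained by parametric and by geometric variations. For regular solutions the first implies the second. The residual allows for a descent flow that is stopped once its dissipation rate is small.

**Theorem 7.** *Assume (A1)–(A5). Let $\varphi_\varepsilon$ be stationary with residual $r_\varepsilon$, where $\sup_\varepsilon j_\varepsilon(\varphi_\varepsilon)<\infty$ and $\varepsilon^{-1}\|r_\varepsilon\|_{L^2}^2\to0$. Then a subsequence has an integral limit $(\varphi_0,\mu)$. The states and adjoint states converge strongly in $H^1$ to those of $\varphi_0$, and $\lambda_\varepsilon\to\lambda_0\ge0$. The design $\varphi_0$ satisfies the volume constraint, $\lambda_0(\int\varphi_0-\beta|\Omega|)=0$, and*

$$
\gamma\,\delta\mu(X)+\int_\Omega(\mathcal S_0+\lambda_0\varphi_0I):DX=\int_\Omega\mathbf k_0\cdot X\qquad\forall X\in C_c^1(\Omega,\mathbb R^d). \tag{6}
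$$

**Remark 8.** For $\theta\equiv1$ and Euclidean $F$, equation (6) is the sharp interface optimality condition of [7]. By property 4 of Definition 2, the only possible interior defect consists of pairs of collapsed interfaces. These do occur. Take $J=0$, $F=|\cdot|$ and an inactive volume constraint. The function $-\cos(x_1/\varepsilon)$ on $\{0\le x_1\le k\pi\varepsilon\}$, extended by constants, is stationary and gives $\theta=k$.

### 2.4 The anisotropic Allen–Cahn equation

We now consider the $L^2$-gradient flow of $E_\varepsilon$ with natural boundary conditions,

$$
\varepsilon\partial_t\varphi_\varepsilon=\varepsilon\operatorname{div}DG(\nabla\varphi_\varepsilon)-\varepsilon^{-1}\psi'(\varphi_\varepsilon). \tag{7}
$$

For the double obstacle potential this is understood as a variational inequality. Since $E_\varepsilon$ is semiconvex, there is a unique global solution for all data of finite energy [9].

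**Theorem 9.** *Assume (A1)–(A3). Let $\varphi_\varepsilon$ solve (7), with $|\varphi_\varepsilon(0)|\le1$ and $\sup_\varepsilon E_\varepsilon(\varphi_\varepsilon(0))<\infty$. Along a subsequence, $\varphi_\varepsilon(t)\to\varphi_0(t)$ in $L^1$ and $e_\varepsilon(t)\,dx\rightharpoonup\mu_t$ in $\Omega$ for every $t\ge0$. Moreover:*

1. *For a.e. $t$, $\mu_t$ is an integral varifold whose multiplicity is odd exactly on $\Omega\cap\partial^*\{\varphi_0(t)=1\}$, up to a null set. There is a normal field $H\in L^2(\mu_t\,dt)$ with $\delta\mu_t(X)=-\int H\cdot X\,d\mu_t$.*
2. *For all $0\le t_1<t_2$ and all nonnegative $\zeta\in C_c^2(\Omega\times[0,\infty))$, Brakke's inequality holds:*
$$
\Big[\int\zeta\,d\mu_t\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\zeta-\zeta F(H)^2+DG(H)\cdot\nabla\zeta\big)\,d\mu_t\,dt. \tag{8}
$$
3. *The phase $\varphi_0$ is $\frac12$-Hölder continuous in time with values in $L^1(\Omega)$, and $\partial_t\varphi_0+DG(H)\cdot D_x\varphi_0=0$ as measures.*

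**Remark 10.** On a smooth interface $H=-\kappa_F\nu/F(\nu)$, where $\kappa_F=\operatorname{div}DF(\nu)$. The normal velocity is therefore $-F(\nu)\kappa_F$, which is the anisotropic mean curvature flow of [5]. Taking recovery sequences [8] as data, we obtain an integral anisotropic Brakke flow starting from any set of finite perimeter. We are not aware of an earlier existence theorem of this generality. Assertions 1 and 3 prevent the phase boundary from vanishing suddenly.

Theorems 7 and 9 are proved in Section 5.

## 3 Derivation of the entropy estimate

Consider the compact convex set

$$
\mathcal B:=\Big\{I-\int_{S^n}N\,d\pi:\ \pi\ge0,\ \pi(S^n)\le1\Big\}.
$$

It contains $I$, and (2) shows that $T_\varepsilon+\xi_\varepsilon^+N(\nu_\varepsilon)\in e_\varepsilon\mathcal B$. The next lemma is the atomic condition of [13].

**Lemma 11.** *If $(I-\int N\,d\pi)a=0$ with $|a|=1$ and $\pi$ as above, then $\pi$ is a probability measure on $\{\pm a\}$. In particular, every matrix in $\mathcal B$ has rank at least $n$.*

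*Proof.* We have $F(N(p)a)=|DF(p)\cdot a|\le F(a)$. By strict convexity, equality holds only for $p=\pm a$. The claim follows from $F(a)\le\int F(N(p)a)\,d\pi(p)$. $\square$

Let $P_t$ be the heat semigroup on a flat $d$-dimensional torus $\mathbb T$. For a positive $m\in L^1(\mathbb T)$ set

$$
\ell(y,t):=P_t\big[\log(\sqrt t\,P_tm)\big](y).
$$

This is an averaged logarithm of the $n$-dimensional density ratio of $m$ at scale $\sqrt t$.

**Proposition 12.** *Let $A$ be a matrix field with $|A|\le\Lambda$ and $\operatorname{div}(Am)=0$ on $\mathbb T$. There are a constant $C=C(d,F,\Lambda)$ and a Borel set $Y\subset\mathbb T$ such that*

$$
\int_{\mathbb T\setminus Y}m\le C\int_{\mathbb T}\operatorname{dist}(A,\mathcal B)^2\,m \tag{9}
$$

*and, for all $0<t_0<t_1$ and all measurable $w$ with $0\le w\le\chi_Y$,*

$$
\int_{\mathbb T}\big(\ell(\cdot,t_0)-\ell(\cdot,t_1)\big)\,w\,m\le C\int_{\mathbb T}m. \tag{10}
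$$

The point is that the right-hand side of (10) does not depend on $t_1/t_0$.

*Proof.* Write $m_t:=P_tm$ and $f:=\log m_t$. For a bounded function $a$, define the weighted average $a_t:=P_t(am)/m_t$. Direct differentiation gives $(\partial_t-\Delta)(a_t^2m_t)=-2|\nabla a_t|^2m_t$. Therefore

$$
\int_0^\infty\!\!\int_{\mathbb T}|\nabla a_t|^2m_t\le\frac12\int_{\mathbb T}a^2m. \tag{11}
$$

Since $\operatorname{div}(A_tm_t)=0$, we also have

$$
A_t\nabla f=-\operatorname{div}A_t. \tag{12}
$$

*Step 1: The set $Y$.* By Lemma 11 and compactness, there is $\delta>0$ such that every matrix within distance $2\delta$ of $\mathcal B$ has at least $n$ singular values $\ge\delta$. Let

$$
Y:=\{y:\ \operatorname{dist}(P_tA_t(y),\mathcal B)\le\delta\text{ for all }t>0\}.
$$

For $a:=\operatorname{dist}(A,\mathcal B)$, convexity gives $\operatorname{dist}(P_tA_t,\mathcal B)\le P_ta_t$.

We estimate the supremum over $t$ by Rota's argument [31]. Let $X_t$ be the Brownian motion with generator $\Delta$ and initial law $m/\int m$. Then $a_t(X_t)=\mathbb E[a(X_0)\mid X_s,\ s\ge t]$ is a reverse martingale, and $P_ta_t(X_0)=\mathbb E[a_t(X_t)\mid X_0]$. The inequalities of Jensen and Doob yield

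$$
\int\sup_t(P_ta_t)^2\,m\le4\int a^2m.
$$

This proves (9).

*Step 2: The directions controlled by (12).* Choose a smooth $\rho:\mathbb R\to[0,1]$ that vanishes near $0$ and equals $1$ on $[\delta^2,\infty)$. Define $R:=\rho(A_t^TA_t)$ by functional calculus, and denote its columns by $R_i$. Then $R$ is a smooth function of $A_t$, with $0\le R\le I$ and $R^2\le CA_t^TA_t$. By (12),

$$
|\nabla R|+|R\nabla f|\le C|\nabla A_t|. \tag{13}
$$

Moreover, $|R|^2\ge n$ wherever $\operatorname{dist}(A_t,\mathcal B)\le2\delta$. For $y\in Y$ it follows that, everywhere on $\mathbb T$,

$$
n-|R|^2\le n\delta^{-2}|A_t-P_tA_t(y)|^2.
$$

The Gaussian Poincaré inequality then gives

$$
P_t\big[n-|R|^2\big](y)\le2tn\delta^{-2}\,P_t\big[|\nabla A_t|^2\big](y)\qquad(y\in Y). \tag{14}
$$

*Step 3: Differentiating $\ell$.* Regard all functions as periodic on $\mathbb R^d$. Let $g$ be the heat kernel at time $t$ centred at $y$, and put $z:=(x-y)/(2t)$. Then

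$$
\nabla g=-zg,\qquad D^2g=\Big(z\otimes z-\frac I{2t}\Big)g. \tag{15}
$$

Since $\partial_tf=\Delta f+|\nabla f|^2$, we obtain the following form of de Bruijn's identity:

$$
\partial_t\ell(y,t)=\frac1{2t}+\int(2\Delta f+|\nabla f|^2)\,g=\int|\nabla f+z|^2g-\frac n{2t}.
$$

We bound the integrand from below by

$$
|\nabla f+z|^2\ge|R(\nabla f+z)|^2\ge\sum_i\Big(2(R_i\cdot\nabla f)(R_i\cdot z)+(R_i\cdot z)^2\Big).
$$

Integration by parts with (15) gives

$$
\partial_t\ell\ge P_t\Big[\frac{|R|^2-n}{2t}+\sum_i\Big(2\operatorname{div}\big((R_i\cdot\nabla f)R_i\big)+\operatorname{div}\operatorname{div}(R_i\otimes R_i)\Big)\Big].
$$

For the last term we use the identity

$$
\operatorname{div}\operatorname{div}(R_i\otimes R_i)=2\operatorname{div}(R_i\operatorname{div}R_i)+\operatorname{tr}\big((DR_i)^2\big)-(\operatorname{div}R_i)^2.
$$

Together with (13) and (14), it shows that on $Y$

$$
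\partial_t\ell\ge P_t\big[\operatorname{div}V-C|\nabla A_t|^2\big],\qquad V:=2\sum_i(R_i\cdot\nabla f+\operatorname{div}R_i)R_i. \tag{16}
$$

Because $V$ is a combination of the columns $R_i$, estimate (13) gives both

$$
|V|\le C|\nabla A_t|\qquad\text{and}\qquad|V\cdot\nabla f|\le C|\nabla A_t|^2 .
$$

*Step 4: Integration.* Multiply (16) by $wm$. Since $P_t$ is symmetric, $P_t(wm)=w_tm_t$ and $0\le w_t\le1$, we get

$$
\begin{aligned}
\frac d{dt}\int\ell\,w\,m&\ge-\int\big(V\cdot\nabla w_t+w_tV\cdot\nabla f+C|\nabla A_t|^2\big)m_t\\
&\ge-C\int\big(|\nabla w_t|^2+|\nabla A_t|^2\big)m_t .
\end{aligned}
$$

Integrating in $t$ and applying (11) to $w$ and to the entries of $A$ proves (10). $\square$

## 4 Proof of the compactness theorem

Throughout this section the hypotheses of Theorem 3 hold. The gradient of the Newtonian potential of $b_\varepsilon$ is bounded in $L^p(\Omega)$ for $1<p<d/n$. Adding it to $\Sigma_\varepsilon$, we may assume $b_\varepsilon=0$.

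Since $|\nabla\Phi(\varphi_\varepsilon)|\le Ce_\varepsilon$, a subsequence satisfies property 1 of Definition 2, see [26]. We may also assume that $\mu_\varepsilon:=e_\varepsilon\,dx\rightharpoonup\mu$ for a finite measure $\mu$ on $\Omega$, and that $\Sigma_\varepsilon\rightharpoonup\Sigma$ and $|\Sigma_\varepsilon|\rightharpoonup\varsigma$ weakly in $L^1$. We write $I_{\varepsilon,\varrho}:=\{|\varphi_\varepsilon|\le1-\varrho\}$. The energy bound gives $|I_{\varepsilon,\varrho}|\le C_\varrho\varepsilon$.

### 4.1 Estimates at the scale of the interface

**Lemma 13.** *For $0<\varrho\le\frac14$ and $\zeta\in C^1_c(\Omega,[0,1])$,*

$$
\limsup_{\varepsilon\to0}\int_{\Omega\setminus I_{\varepsilon,\varrho}}\zeta e_\varepsilon\le4\varrho\int\zeta\,d\mu.
$$

*In particular, $e_\varepsilon\chi_{\{|\varphi_\varepsilon|>1\}}\to0$ in $L^1_{loc}$.*

*Proof.* Let $g$ be the continuous odd function with $g(s)=s-1$ for $s\ge1-\varrho$ that is linear on $[-1+\varrho,1-\varrho]$. Put $\mathsf d(s):=||s|-1|$. On $K$ we have $|g|\le\mathsf d\le C\sqrt\psi$ and $\psi'g\ge0$. For $|s|>1-\varrho$ we have $\psi'g\ge\frac34\psi$.

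Test (3) with $\zeta g(\varphi_\varepsilon)$. If $K=\mathbb R$, truncate $g$ first and use monotone convergence. This gives

$$
\frac34\int_{\Omega\setminus I_{\varepsilon,\varrho}}\zeta e_\varepsilon\le3\varrho\int\zeta e_\varepsilon+\int|v_\varepsilon|\,\mathsf d(\varphi_\varepsilon)+C\varepsilon\int|\nabla\zeta|e_\varepsilon .
$$

Since $\mathsf d(\varphi_\varepsilon)\to0$ in measure, the middle term tends to zero by (H1). $\square$

The hypotheses give no pointwise control of $\nabla\varphi_\varepsilon$. We therefore construct a more regular function nearby.

**Lemma 14.** *For every ball $B\Subset\Omega$ there are $\tilde\varphi_\varepsilon:B\to[-1,1]$ with*

$$
\int_B\varepsilon|\nabla(\varphi_\varepsilon-\tilde\varphi_\varepsilon)|^2+\varepsilon^{-1}|\varphi_\varepsilon-\tilde\varphi_\varepsilon|^2\to0. \tag{17}
$$

*For some $\alpha>0$, the functions $\tilde\varphi_\varepsilon(x+\varepsilon\,\cdot)$ with $B_{2\varepsilon}(x)\subset B$ are uniformly bounded in $C^{1,\alpha}(B_1)$.*

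*Proof.* We omit the index $\varepsilon$. Let $\bar\varphi$ be the truncation of $\varphi$ at $\pm1$, and $\bar v$ the truncation of $v$ at $\pm\varepsilon^{-1/2}$. Equi-integrability gives $\|v-\bar v\|_{L^1}\to0$. Let $\tilde\varphi$ minimize

$$
\int_B\varepsilon G(\nabla\eta)+\frac1{2\varepsilon}(\eta-\bar\varphi)^2+\Big(\frac{\psi'(\bar\varphi)}\varepsilon-\bar v\Big)\eta
$$

among $\eta\in\bar\varphi+H^1_0(B)$ with $|\eta|\le1$. Put $z:=\bar\varphi-\tilde\varphi$. We test (3) with $z$, and compare $\tilde\varphi$ with $\bar\varphi$ in its own variational inequality. Subtraction yields

$$
\int_B\varepsilon\big(DG(\nabla\varphi)-DG(\nabla\tilde\varphi)\big)\cdot\nabla z+\frac{z^2}\varepsilon+\frac{(\psi'(\varphi)-\psi'(\bar\varphi))z}\varepsilon\le2\|v-\bar v\|_{L^1}.
$$

The third term is nonnegative. The first is at least $c\varepsilon|\nabla z|^2-Ce\chi_{\{|\varphi|>1\}}$. Lemma 13 now gives (17).

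The rescaled function $U=\tilde\varphi(x+\varepsilon\,\cdot)$ solves a problem with constant obstacles and bounded right-hand side. With $z$ and $\bar v$ evaluated at the corresponding points,

$$
\operatorname{div}DG(\nabla U)=\psi'(U+z)-z-\varepsilon\bar v\qquad\text{in }\{|U|<1\}. \tag{18}
$$

The Lewy–Stampacchia inequality gives $|\operatorname{div}DG(\nabla U)|\le C$ in all of $B_2$. The De Giorgi–Nash theorem, applied to difference quotients, gives the $C^{1,\alpha}$ bound. $\square$

The next lemma is an anisotropic $L^1$ version of a result of Chen [11].

**Lemma 15.** *$\xi_\varepsilon^+\to0$ in $L^1_{loc}(\Omega)$.*

*Proof. Step 1.* We first prove Modica's inequality [25] in the form needed here, following [10, 12]. Let $U:\mathbb R^d\to[-1,1]$ be uniformly $C^{1,\alpha}$ and solve $\operatorname{div}DG(\nabla U)=\psi'(U)$ in $\{|U|<1\}$. We claim that $\Xi:=G(\nabla U)-\psi(U)\le0$.

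Suppose $\sup\Xi>0$. Passing to a limit of translates, we may assume that the supremum is attained. In $\{\Xi>0\}$ we have $\nabla U\ne0$, so $|U|<1$ and $U$ is smooth there. Put

$$
a:=D^2G(\nabla U),\qquad Q:=a^{1/2}D^2U\,a^{1/2},\qquad\omega:=a^{1/2}\nabla U.
$$

Differentiating the equation and using $a\nabla U=DG(\nabla U)$ gives

$$
\operatorname{div}(a\nabla\Xi)=|Q|^2-\psi'(U)^2,\qquad Q\omega=a^{1/2}\nabla\Xi+\psi'(U)\omega .
$$

Since $|Q|^2|\omega|^2\ge|Q\omega|^2$, it follows that

$$
\operatorname{div}(a\nabla\Xi)\ge2\psi'(U)|\omega|^{-2}DG(\nabla U)\cdot\nabla\Xi.
$$

By the strong maximum principle, $\Xi$ is a positive constant on $\mathbb R^d$. Then $\inf|\nabla U|>0$, which is impossible for a bounded $C^1$ function.

*Step 2.* Fix balls $B'\Subset B\Subset\Omega$ and $\delta>0$. Let $\tilde\xi_\varepsilon$ be the discrepancy of $\tilde\varphi_\varepsilon$, and let $z_\varepsilon$ be as in the previous proof. There is $L$ such that, for small $\varepsilon$ and $x\in B'$,

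$$
\tilde\xi_\varepsilon(x)>\delta/\varepsilon\quad\Longrightarrow\quad\int_{B_{L\varepsilon}(x)}z_\varepsilon^2\ge\varepsilon^d/L.
$$

Otherwise, rescaling and passing to the limit in (18) would contradict Step 1.

By Fubini's theorem and (17), the set of such $x$ has measure at most $C_L\int_Bz_\varepsilon^2=o(\varepsilon)$. Since $\tilde\xi_\varepsilon\le C/\varepsilon$ and $|I_{\varepsilon,\varrho}|\le C_\varrho\varepsilon$, we obtain

$$
\limsup_{\varepsilon\to0}\int_{B'\cap I_{\varepsilon,\varrho}}\tilde\xi_\varepsilon^+\le C_\varrho\delta.
$$

By (17) and the Cauchy–Schwarz inequality, $\int_{B'\cap I_{\varepsilon,\varrho}}|\xi_\varepsilon-\tilde\xi_\varepsilon|\to0$. Outside $I_{\varepsilon,\varrho}$ we use $\xi_\varepsilon^+\le e_\varepsilon$ and Lemma 13. Letting $\delta\to0$ and then $\varrho\to0$ finishes the proof. $\square$

Tile $\mathbb R^d$ by cubes of side $\varepsilon$. Let $S_{\varepsilon,\tau}$ be the union of the cubes $Q\subset\Omega$ with $\mu_\varepsilon(Q)\ge\tau\varepsilon^n$.

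**Lemma 16.** *For $\Omega'\Subset\Omega$ we have $\lim_{\tau\to0}\limsup_{\varepsilon\to0}\mu_\varepsilon(\Omega'\setminus S_{\varepsilon,\tau})=0$.*

*Proof.* Take $g\in C_c^\infty(-1,1)$ equal to $1$ on $[-1+\varrho,1-\varrho]$. Then $\varepsilon^{-1}|g(\varphi_\varepsilon)|+|\nabla g(\varphi_\varepsilon)|\le C_\varrho e_\varepsilon$. On a cube with $\mu_\varepsilon(Q)<\tau\varepsilon^n$, the embedding $W^{1,1}\subset L^{d/n}$ yields

$$
|Q\cap I_{\varepsilon,\varrho}|\le C_\varrho\,\mu_\varepsilon(Q)^{d/n}\le C_\varrho\,\tau^{1/n}\varepsilon\,\mu_\varepsilon(Q).
$$

Since $e_\varepsilon\le2\psi(\varphi_\varepsilon)/\varepsilon+\xi_\varepsilon^+$, Lemmas 13 and 15 bound the upper limit in $\varepsilon$ by $C_\varrho\tau^{1/n}+C\varrho$. Let $\tau\to0$ and then $\varrho\to0$. $\square$

### 4.2 Rectifiability and equipartition of energy

The entropy estimate carries the density bound of Lemma 16 from scale $\varepsilon$ to scales of order one.

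**Lemma 17.** *For $\mu$-a.e. $y$ we have $\limsup_{r\to0}r^{-n}\mu(B_r(y))>0$.*

*Proof.* Fix an open $\Omega'\Subset\Omega$ and $\zeta\in C_c^\infty(\Omega,[0,1])$ equal to $1$ near $\overline{\Omega'}$. View $\Omega$ as a subset of a large torus. The field

$$
\operatorname{div}\big(\zeta(T_\varepsilon-\Sigma_\varepsilon)\big)=(T_\varepsilon-\Sigma_\varepsilon)\nabla\zeta
$$

has mean zero and is bounded in $L^1$. It is therefore the divergence of a field bounded in $L^p$ for some $p>1$. Hence $\operatorname{div}(\zeta T_\varepsilon-\hat\Sigma_\varepsilon)=0$ on $\mathbb T$ with $(\hat\Sigma_\varepsilon)$ equi-integrable. We may assume $|\hat\Sigma_\varepsilon|\rightharpoonup\hat\varsigma$ in $L^1$.

For $L\ge1$, apply Proposition 12 to

$$
m^\varepsilon:=\zeta e_\varepsilon+|\hat\Sigma_\varepsilon|+L,\qquad A^\varepsilon:=\frac{\zeta T_\varepsilon-\hat\Sigma_\varepsilon+LI}{m^\varepsilon}.
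$$

The fields $A^\varepsilon$ are bounded independently of $\varepsilon$ and $L$. Denote the resulting objects by $\ell_\varepsilon$ and $Y_\varepsilon$. By convexity,

$$
\frac{\zeta\big(T_\varepsilon+\xi_\varepsilon^+N(\nu_\varepsilon)\big)+(|\hat\Sigma_\varepsilon|+L)I}{m^\varepsilon}\in\mathcal B.
$$

Thus (9) gives

$$
\mu_\varepsilon(\Omega'\setminus Y_\varepsilon)\le C\int\Big(\zeta\xi_\varepsilon^++\frac{|\hat\Sigma_\varepsilon|^2}{|\hat\Sigma_\varepsilon|+L}\Big). \tag{19}
$$

By Lemma 15 and equi-integrability, the upper limit of (19) in $\varepsilon$ tends to zero as $L\to\infty$.

Suppose that $\mu(B_r(y))=o(r^n)$ on a subset of $\Omega'$ of positive $\mu$-measure. Besicovitch's differentiation theorem gives $\int_{B_r(y)}\hat\varsigma=O(\mu(B_r(y)))$ for $\mu$-a.e. $y$. The limit $m:=\zeta\mu+(\hat\varsigma+L)\,dx$ of $m^\varepsilon$ therefore satisfies $\sqrt t\,P_{2t}m(y)\to0$ as $t\to0$, at $\mu$-a.e. point of this subset. By Egorov's theorem the convergence is uniform on a compact $Z\subset\Omega'$ with $\mu(Z)>0$. The set $Z$ can be chosen independently of $L$.

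By (19) and Lemma 16, we can fix $L$ and $\tau$ such that

$$
\limsup_{\varepsilon\to0}\mu_\varepsilon\big(\Omega'\setminus(Y_\varepsilon\cap S_{\varepsilon,\tau})\big)\le\tfrac12\mu(Z).
$$

Given $k>0$, choose $t>0$ and an open $O$ with $Z\subset O\subset\Omega'$ such that $\log(\sqrt t\,P_{2t}m)<-k$ on $\overline O$. Since $P_{2t}m^\varepsilon\to P_{2t}m$ uniformly, Jensen's inequality gives

$$
\ell_\varepsilon(\cdot,t)\le-k\quad\text{on }O\text{ for small }\varepsilon .
$$

On the other hand, for $y\in\Omega'\cap S_{\varepsilon,\tau}$ the cube containing $y$ gives

$$
\varepsilon P_{\varepsilon^2}m^\varepsilon(x)\ge c\tau\exp\big(-|x-y|^2/(2\varepsilon^2)\big).
$$

Consequently $\ell_\varepsilon(y,\varepsilon^2)\ge\log\tau-C$.

We apply (10) with $t_0=\varepsilon^2$, $t_1=t$ and $w=\chi_{O\cap Y_\varepsilon\cap S_{\varepsilon,\tau}}\,e_\varepsilon/m^\varepsilon$. For large $k$, letting $\varepsilon\to0$ gives

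$$
\tfrac12(k+\log\tau-C)\,\mu(Z)\le C\,m(\mathbb T).
$$

This is impossible as $k\to\infty$. $\square$

We use the following result of Arroyo-Rabasa, De Philippis, Hirsch and Rindler [4, Proposition 3.1]. *Let $\mathbf Z$ be a matrix-valued measure whose divergence is a measure, and assume that $d\mathbf Z/d|\mathbf Z|$ has rank at least $n$ almost everywhere. Then the restriction of $|\mathbf Z|$ to the set of positive upper $n$-density is absolutely continuous with respect to $\mathcal H^n$ on a countably $n$-rectifiable set.*

**Lemma 18.** *We have $\mu=\vartheta F(\nu)\mathcal H^n\llcorner M$ with $M$ countably $n$-rectifiable and $\vartheta>0$. Properties 2 and 3 of Definition 2 hold.*

*Proof.* The images of $(e_\varepsilon+\xi_\varepsilon)\,dx$ under $x\mapsto(x,\nu_\varepsilon)$ converge along a subsequence to $\mu\otimes\pi_x$. Lemma 15 gives $\pi_x(S^n)\le1$. Hence $T_\varepsilon\rightharpoonup A\mu$, where $A(x)=I-\int N\,d\pi_x\in\mathcal B$.

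By Lemma 17, $\mu$ is singular with respect to Lebesgue measure. By Fubini's theorem, there is $c\in\mathbb R$ such that $cI-\Sigma$ is invertible a.e. The measure

$$
\mathbf Z:=A\mu+(cI-\Sigma)\,dx
$$

is divergence free and satisfies the rank condition by Lemma 11. Also $\mu\le C|\mathbf Z|$. The cited result and Lemma 17 give the representation of $\mu$.

At $\mu$-a.e. $x$, the measure $\mu$ has an approximate tangent plane, $x$ is a Lebesgue point of $A$, and $\int_{B_r(x)}\varsigma=o(r^n)$. Blowing up $\operatorname{div}\mathbf Z=0$ at such a point gives $\operatorname{div}(A(x)\mathcal H^n\llcorner\nu(x)^\perp)=0$, that is, $A(x)\nu(x)=0$. By Lemma 11, $\pi_x$ is a probability measure on $\{\pm\nu(x)\}$.

It follows that $\xi_\varepsilon\rightharpoonup0$. Since $|\xi_\varepsilon|=2\xi_\varepsilon^+-\xi_\varepsilon$, Lemma 15 gives property 2. Property 3 then follows from the form of $\pi_x$. $\square$

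### 4.3 Integrality

We recall Allard's strong constancy lemma [2], with a proof along the lines of [13].

**Lemma 19.** *Let $f_k\ge0$ be bounded in $L^1$ on an open subset of $\mathbb R^n$. Assume $\nabla f_k=\operatorname{div}R_k+g_k$, with $R_k\to0$ in $L^1$ and $g_k$ bounded in $L^1$. Then $(f_k)$ is precompact in $L^1_{loc}$.*

*Proof.* After a cut-off and a mollification, all functions are smooth and supported in a fixed ball. Write $f_k=a_k+c_k$ with $a_k=\Delta^{-1}\operatorname{div}\operatorname{div}R_k$ and $c_k=\Delta^{-1}\operatorname{div}g_k$. The sequence $(c_k)$ is precompact in $L^1_{loc}$. The $a_k$ tend to zero in distributions and, by the weak $(1,1)$ inequality, in measure. Since $a_k^-\le|c_k|$, Vitali's theorem gives $a_k^-\to0$ in $L^1_{loc}$. Hence $|a_k|=a_k+2a_k^-\to0$ in $L^1_{loc}$. $\square$

*Proof of Theorem 3.* Since $|D\varphi_0|\le C\mu$, the set $\Gamma:=\Omega\cap\partial^*\{\varphi_0=1\}$ lies in $M$ up to a null set. It remains to show that $\vartheta/c_0$ is an odd integer a.e. on $\Gamma$ and an even integer a.e. on $M\setminus\Gamma$.

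*Step 1: Blow-up.* At $\mu$-a.e. $x_0$, the measure $\mu$ has a tangent plane, $x_0$ is a Lebesgue point of $\nu\otimes\nu$, and $\int_{B_r(x_0)}\varsigma=o(r^n)$. In addition, the blow-ups of $\varphi_0$ converge to a function $a$ with constant values $a_\pm\in\{\pm1\}$ on the two sides of the plane. Here $a_+\ne a_-$ exactly when $x_0\in\Gamma$.

Fix such a point and coordinates $y=(y',y_d)$ in which the plane is $\{y_d=0\}$. Write $\vartheta=\vartheta(x_0)$ and $F_0=F(\nu(x_0))$, and fix $0<\varrho<\frac18$.

Under $x=x_0+ry$, the parameter $\varepsilon$ becomes $\varepsilon/r$, while $e,\xi,T,\Sigma$ are multiplied by $r$. Letting first $\varepsilon\to0$ and then $r\to0$, we find a diagonal sequence $\varphi_k,\tilde\varphi_k$ on $Q=(-2,2)^d$ with parameters $\varepsilon_k\to0$. By Lemmas 13, 14 and 18 it can be chosen so that

$$
e_k\,dy\rightharpoonup\vartheta F_0\,\mathcal H^n\llcorner\{y_d=0\},\qquad\int_{Q\cap\{|\varphi_k|>1-2\varrho\}}e_k\le C\varrho\vartheta,\qquad\int_Q(|\Sigma_k|+\omega_k)\to0,
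$$

where

$$
\begin{aligned}
\omega_k:={}&|\xi_k|+\varepsilon_k|\nabla'\varphi_k|^2+e_k\chi_{\{|y_d|\ge1/2\}}+|\varphi_k-a|\\
&+\varepsilon_k|\nabla(\varphi_k-\tilde\varphi_k)|^2+\varepsilon_k^{-1}|\varphi_k-\tilde\varphi_k|^2 .
\end{aligned}
$$

*Step 2: Choice of a line.* Let $\chi\in C_c^\infty((-2,2),[0,1])$ equal $1$ on $[-1,1]$, and put $f_k(y'):=\int\chi e_k\,dy_d$. For $i\le n$, the entries of $T_k$ satisfy

$$
|(T_k)_{ij}-e_k\delta_{ij}|\le C\varepsilon_k|\nabla'\varphi_k||\nabla\varphi_k|\to0\quad\text{in }L^1(Q).
$$

Testing (H2) with horizontal fields $\chi(y_d)X'(y')$ therefore gives $\nabla'f_k=\operatorname{div}'R_k+g_k$ with $R_k,g_k\to0$ in $L^1$. By Lemma 19, $f_k\to\vartheta F_0$ in $L^1((-1,1)^n)$.

By Chebyshev's inequality there are points $y_k'$ with $f_k(y_k')\to\vartheta F_0$ and $\int\omega_k(y_k',\cdot)\to0$. We choose them so that, on the vertical line through $y_k'$, the function $\varphi_k$ is in $H^1$ and has energy at most $C\varrho\vartheta$ in $\{|\varphi_k|>1-2\varrho\}$.

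Set $u_k(s):=\varphi_k(y_k',\varepsilon_kF_0s)$ for $|s|\le(\varepsilon_kF_0)^{-1}$, and define $\tilde u_k$ in the same way. Then

$$
\int\tfrac12(u_k')^2+\psi(u_k)\to\vartheta,\qquad\int\big|\tfrac12(u_k')^2-\psi(u_k)\big|\to0,\qquad\|u_k-\tilde u_k\|_{H^1}\to0 .
$$

In particular $u_k-\tilde u_k\to0$ uniformly. On each of the two segments where $\frac12\le|y_d|\le1$, the oscillation of $\Phi(u_k)$ tends to zero. Hence the endpoint values of $u_k$ and $\tilde u_k$ tend to $a_\pm$.

*Step 3: Counting transitions.* Let $J_k:=\{|\tilde u_k|<1-\varrho\}$. The $\tilde u_k$ are uniformly $C^{1,\alpha}$. Thus $\psi(u_k)\ge c_\varrho>0$ on a neighbourhood of $J_k$ of fixed width, and this neighbourhood has bounded length. On it, $\frac12(\tilde u_k')^2-\psi(\tilde u_k)\to0$ in $L^1$. By equicontinuity, this convergence is uniform on $J_k$.

For large $k$, the derivative $\tilde u_k'$ therefore has no zero in $J_k$. Each component of $J_k$ is a monotone transition between $-1+\varrho$ and $1-\varrho$. Their number $p_k$ is odd exactly when $a_+\ne a_-$, and

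$$
\int_{J_k}\tfrac12(u_k')^2+\psi(u_k)=\int_{J_k}|\tilde u_k'|\sqrt{2\psi(\tilde u_k)}+o(1)=p_k\int_{-1+\varrho}^{1-\varrho}\sqrt{2\psi}+o(1).
$$

Outside $J_k$ we have $|u_k|>1-2\varrho$, so the energy there is at most $C\varrho\vartheta$. Consequently there is an integer $p$ of the required parity with

$$
\Big|\vartheta-p\int_{-1+\varrho}^{1-\varrho}\sqrt{2\psi}\Big|\le C\varrho\vartheta.
$$

Letting $\varrho\to0$ completes the proof. $\square$

## 5 Proofs of the sharp interface limits

*Proof of Theorem 7.* The states are uniformly bounded in $H^1$, so $J(\mathbf u_\varepsilon)$ and $E_\varepsilon(\varphi_\varepsilon)$ are bounded. Along a subsequence, $\varphi_\varepsilon\to\varphi_0\in BV(\Omega,\{\pm1\})$ in $L^1$ and a.e.

Subtracting the state equations and using Korn's inequality gives

$$
\|\mathbf u_\varepsilon-\mathbf u_0\|_{H^1}\le C\big\|\mathcal C(\varphi_\varepsilon)\big(\mathcal E(\mathbf u_0)-\overline{\mathcal E}(\varphi_\varepsilon)\big)-\sigma_0\big\|_{L^2}.
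$$

The right-hand side tends to zero by dominated convergence. By (A5), $J'(\mathbf u_\varepsilon)\to J'(\mathbf u_0)$ in the dual of $\mathbf H^1_D$. The same argument then gives $\mathbf q_\varepsilon\to\mathbf q_0$ in $H^1$.

It follows that $W_\varepsilon$, $\mathcal S_\varepsilon$ and $\mathbf k_\varepsilon$ converge in $L^1$ and are thus equi-integrable. The assumption on the residual and the energy bound give $r_\varepsilon\to0$ and $r_\varepsilon\nabla\varphi_\varepsilon\to0$ in $L^1$.

If $\lambda_\varepsilon\neq0$ for infinitely many $\varepsilon$, then $\int\varphi_0=\beta|\Omega|$, so $\varphi_0$ is not constant. Choose $X\in C^1_c(\Omega,\mathbb R^d)$ with $\int\varphi_0\operatorname{div}X\ne0$. Then (5) shows that $(\lambda_\varepsilon)$ is bounded. In either case we may assume $\lambda_\varepsilon\to\lambda_0$.

Now (H1) holds, and (5) is (H2) with

$$
\Sigma_\varepsilon=-\gamma^{-1}(\mathcal S_\varepsilon+\lambda_\varepsilon\varphi_\varepsilon I),\qquad b_\varepsilon=-\gamma^{-1}(\mathbf k_\varepsilon+r_\varepsilon\nabla\varphi_\varepsilon).
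$$

Theorem 3 provides an integral limit. Passing to the limit in (5), in the volume constraint and in the complementarity condition proves the remaining assertions. $\square$

*Proof of Theorem 9.* We follow the scheme of [22], using Theorem 3 at fixed times.

*Step 1: Compactness.* We have $|\varphi_\varepsilon|\le1$, by the maximum principle if $K=\mathbb R$. For a.e. $t$, the function $v_\varepsilon:=-\varepsilon\partial_t\varphi_\varepsilon\in L^2$ is a chemical potential. The energy identity bounds $E_\varepsilon(\varphi_\varepsilon(t))$ and $\int_0^\infty\mathcal W_\varepsilon\,dt$, where $\mathcal W_\varepsilon:=\varepsilon^{-1}\int_\Omega v_\varepsilon^2$.

Elliptic regularity gives $\varphi_\varepsilon\in L^2_{loc}([0,\infty);H^2_{loc})$. Hence (4) holds. Since $\partial_t\varphi_\varepsilon=0$ a.e. on the contact set, we also have

$$
\frac d{dt}\int\zeta e_\varepsilon=\mathcal R_\varepsilon(t):=\int\partial_t\zeta\,e_\varepsilon-\zeta\frac{v_\varepsilon^2}\varepsilon+v_\varepsilon DG(\nabla\varphi_\varepsilon)\cdot\nabla\zeta. \tag{20}
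$$

For nonnegative $\zeta\in C_c^2$ we have $|\nabla\zeta|^2\le C_\zeta\,\zeta$, so Young's inequality gives $\mathcal R_\varepsilon\le C_\zeta$. Helly's theorem, applied to a countable dense family of test functions, yields one subsequence with $e_\varepsilon(t)\,dx\rightharpoonup\mu_t$ for all $t$. Moreover,

$$
|\nabla\Phi(\varphi_\varepsilon)|\le Ce_\varepsilon,\qquad|\partial_t\Phi(\varphi_\varepsilon)|\le(2e_\varepsilon)^{1/2}(v_\varepsilon^2/\varepsilon)^{1/2}. \tag{21}
$$

The Arzelà–Ascoli theorem gives the convergence of the phases and the Hölder continuity of $\varphi_0$.

*Step 2: Fixed times.* Fix $t$ and any subsequence along which $\mathcal W_\varepsilon(t)$ is bounded. By Fatou's lemma such a subsequence exists for a.e. $t$. Then $v_\varepsilon\to0$ in $L^2$ and $v_\varepsilon\nabla\varphi_\varepsilon$ is bounded in $L^1$. By (4), Theorem 3 applies with $\Sigma_\varepsilon=0$, and the integral limit is necessarily $(\varphi_0(t),\mu_t)$.

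Put

$$
\hat e_\varepsilon:=\varepsilon F(\nabla\varphi_\varepsilon)^2=e_\varepsilon+\xi_\varepsilon,\qquad H_\varepsilon:=v_\varepsilon\nabla\varphi_\varepsilon/\hat e_\varepsilon,
$$

with $H_\varepsilon:=0$ where $\nabla\varphi_\varepsilon=0$. Then

$$
F(H_\varepsilon)^2\hat e_\varepsilon\le v_\varepsilon^2/\varepsilon,\qquad v_\varepsilon DG(\nabla\varphi_\varepsilon)=D^2G(\nu_\varepsilon)H_\varepsilon\hat e_\varepsilon.
$$

Consider the images of $H_\varepsilon\hat e_\varepsilon\,dx$ under $x\mapsto(x,\pm\nu_\varepsilon)$. By Definition 2 and the Cauchy–Schwarz inequality, any limit has an $L^2$ density with respect to the image of $\mu_t$ under $x\mapsto(x,\pm\nu)$. Thus there is $H\in L^2(\mu_t)$ with

$$
\int\Psi(x,\nu_\varepsilon)\cdot H_\varepsilon\,\hat e_\varepsilon\,dx\to\int\Psi(x,\nu)\cdot H\,d\mu_t
$$

for all vector-valued $\Psi\in C_c(\Omega\times S^n)$ that are even in the second variable.

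The choice $\Psi=X$ and (4) give $\delta\mu_t(X)=-\int H\cdot X\,d\mu_t$. Hence $H$ is determined by $\mu_t$, and it is jointly measurable by differentiation of measures. The choice $\Psi=(I-\nu\otimes\nu)X$ shows that $H$ is normal, so $D^2G(\nu)H=DG(H)$. The choice $\Psi=D^2G(\nu)\nabla\zeta$ identifies the limit of the last term in (20). Finally, convexity of $F^2$ gives

$$
\int\zeta F(H)^2\,d\mu_t\le\liminf\int\zeta v_\varepsilon^2/\varepsilon.
$$

Together with Fatou's lemma, this proves assertion 1. It also shows that $\limsup\mathcal R_\varepsilon(t)\le\mathcal R(t)$ along the subsequence, where $\mathcal R(t)$ is the inner integral in (8).

*Step 3: Brakke's inequality.* Let $\delta>0$. Since $\mathcal R_\varepsilon\le C_\zeta$, any subsequence on which $\mathcal R_\varepsilon(t)-\delta\mathcal W_\varepsilon(t)$ is bounded below has $\mathcal W_\varepsilon(t)$ bounded. Step 2 therefore gives

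$$
\limsup_{\varepsilon\to0}\big(\mathcal R_\varepsilon(t)-\delta\mathcal W_\varepsilon(t)\big)\le\mathcal R(t)\quad\text{for a.e. }t
$$

along the whole sequence of Step 1. Integrating (20) and applying Fatou's lemma gives (8) up to an error $C\delta$. Let $\delta\to0$.

*Step 4: Motion of the phases.* We argue as Mugnai and Röger [27] do in the isotropic case. Let $\boldsymbol\mu:=\mu_t\,dt$. By (21), $\varphi_0\in BV_{loc}(\Omega\times(0,\infty))$ and $\partial_t\varphi_0\ll\boldsymbol\mu$.

Let $\boldsymbol\Gamma$ be the reduced boundary of $\{\varphi_0=1\}$ in space-time. Slicing [24, Theorem 18.11] and assertion 1 give $\boldsymbol\mu\llcorner\boldsymbol\Gamma=\frac12c_0\theta F(\nu)|D_x\varphi_0|$. Hence $\boldsymbol\mu\llcorner\boldsymbol\Gamma$ and $\mathcal H^d\llcorner\boldsymbol\Gamma$ have the same null sets.

By (8), the space-time divergence of $(DG(H),1)\boldsymbol\mu$ is nonpositive and is thus a measure. At $\mathcal H^d$-a.e. point of $\boldsymbol\Gamma$, this measure has finite upper $d$-density, $H$ has a Lebesgue point, and $\boldsymbol\mu$ blows up to a positive multiple of the tangent plane. The blow-up of $(DG(H),1)\boldsymbol\mu$ is then divergence free. Thus $(DG(H),1)$ is tangent to $\boldsymbol\Gamma$, which is assertion 3. $\square$

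## 6 Conclusions

Stationary designs of bounded energy converge, along subsequences, to integral varifold solutions of the sharp interface optimality system. This gives a rigorous interpretation of the formal limit for the designs that descent methods compute. The elasticity system enters only through the strong convergence of the state and the adjoint state. The underlying compactness theorem needs no monotonicity formula, and for this reason it also yields the convergence of the anisotropic Allen–Cahn equation to an integral Brakke flow.

The results are interior statements, and both materials have positive stiffness. We do not prove regularity of the limit interface, or a pointwise form of (6) without multiplicity, as is known for sufficiently regular chemical potentials [30]. Theorem 9 contains no elastic forcing. Adding it requires compactness in time of the energy measures, which remains open.
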